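\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{example}[lemma]{Example}
\newtheorem{notation}[lemma]{Notation}

\DeclareMathOperator{\dist}{dist}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Hexagons with three points on a line]{Orientations and finiteness of generalized hexagons with three points on a line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study geometries with finite lines through the orientations which their points induce on their lines. Settling the case of Tits' problem on semi-finite polygons that was singled out by Van Maldeghem, we show that every generalized hexagon with three points on each line is finite. The proof extends to near hexagons. We also show that no semi-finite generalized polygon has an amenable, distance-transitive group of automorphisms.
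\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
For an integer $m\geq 3$, a \emph{generalized $m$-gon} is a geometry of points and lines whose incidence graph has diameter $m$ and girth $2m$. These geometries were introduced by Tits \cite{Tits}. A generalized polygon is \emph{thick} if each of its elements is incident with at least three others. It then has an \emph{order} $(s,t)$: every line has $s+1$ points and every point lies on $t+1$ lines. This paper is concerned with situations in which finiteness of $s$ forces finiteness of $t$.

Once a thick polygon is known to be finite, $t$ is strongly constrained by $s$. For hexagons, Haemers and Roos \cite{HR} showed that $t\leq s^3$, and Cohen and Tits \cite{CT} found all the finite examples with $s=2$. These results depend on counting and on eigenvalues, and they give no information when $t$ is infinite. A thick polygon with $s$ finite and $t$ infinite is called \emph{semi-finite}. The existence problem for such polygons is due to Tits and is Problem~5 in Appendix~E of Van Maldeghem's book \cite{VM}. The following case is described there as `especially tempting'.

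\begin{question}\label{qu}
Is there an infinite generalized hexagon with three points on each line?
\end{question}

We state our results first and then describe the method and the earlier work. The main result is that the answer is negative.

\begin{theorem}\label{main}
Every generalized hexagon with three points on each line is finite.
\end{theorem}

So the classification in \cite{CT} holds without a finiteness hypothesis:

\begin{corollary}\label{class}
Up to isomorphism, there are exactly three thick generalized hexagons with three points on each line: the split Cayley hexagon $H(2)$, its dual, and the dual twisted triality hexagon $T(2,8)$.
\end{corollary}

The proof works in the wider class of near hexagons (Definition~\ref{near}). Two points of a near hexagon are \emph{opposite} if their distance is $3$.

\begin{theorem}\label{nearthm}
There is an absolute constant $c$ such that, in a near hexagon with three points on each line, every point which has an opposite lies on at most $c$ lines.
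\end{theorem}

\begin{corollary}\label{nearcor}
Up to isomorphism, there are only finitely many near hexagons $\Gamma$ with three points on each line which satisfy one of the following conditions, and all of them are finite.
\begin{enumerate}
\item Every point of $\Gamma$ has an opposite.
\item All points of $\Gamma$ lie on the same (possibly infinite) number of lines.
\item Some generalized hexagon with three points on each line is an isometrically embedded subgeometry of $\Gamma$.
\end{enumerate}
\end{corollary}

For arbitrary line size and gonality, we obtain a result under a symmetry assumption.

\begin{theorem}\label{amen}
Suppose that a topological group $G$ acts continuously on a semi-finite generalized polygon, and is distance-transitive on the points. Then $G$ is not amenable.
\end{theorem}

The proof of Theorem~\ref{amen} is adapted from the work of Evans, Hubi\v cka and Ne\v set\v ril \cite{EHN} on sparse graphs. They pass from such a graph to its compact space of orientations, and play a bounded quantity attached to orientations against the infinite valency of the vertices. In their Theorem~3.7, an invariant orientation gives a bound on the number of vertices reachable from a given one, and infinite valency provides one more. In their Theorem~3.8, whose proof they credit to Tsankov, an invariant measure on the orientations bounds a sum which has infinitely many equal, non-zero terms.

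A semi-finite polygon combines the same two features. Its incidence graph is sparse, since lines are finite, but its points have infinite valency. Theorem~\ref{amen} is proved by an analogue of the second argument. In Question~\ref{qu} there is no group, and hence no invariant orientation, but the geometry provides orientations of its own. When lines have three points, the neighbours of a point $u$ form a perfect matching, and each point opposite $u$ orients this matching. We show that if two such orientations, coming from opposite points, differ on only finitely many edges, then the number of these edges is bounded. The same holds for the edges on which they agree (Proposition~\ref{bound}). Infinite valency then allows us to exceed the bound, one step at a time.

\medskip

For generalized quadrangles, finiteness was proved by Cameron \cite{Ca} when $s=2$, by Brouwer \cite{Br} and independently Kantor when $s=3$, and by Cherlin \cite{Ch} when $s=4$. For hexagons, the closest results are due to Bishnoi and De Bruyn, and assume the existence of a subhexagon. In \cite{BDB1} they prove, with the aid of a computer, that a near hexagon with three points on each line is finite if it contains an isometrically embedded generalized hexagon of order $(2,2)$. In \cite{BDB2} they treat generalized hexagons which contain the split Cayley hexagon $H(q)$ or its dual as a full subgeometry, for $q\leq 4$. They ask about subhexagons of order $(q,1)$, noting that their techniques fail even for $q=2$. Theorem~\ref{main} needs no subhexagon and no computation, and Corollary~\ref{nearcor}(3) contains the finiteness theorem of \cite{BDB1}.

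Section~\ref{background} collects definitions and the results which we quote. The theorems on hexagons are proved in Section~\ref{hex}, and Theorem~\ref{amen} in Section~\ref{nonamen}.

\section{Background}\label{background}

Everything in this section is standard. Geometries may be infinite throughout.

\subsection{Near polygons and generalized polygons}
A \emph{partial linear space} consists of a set of points and a family of subsets, called lines, such that each line has at least two points and two distinct points lie on at most one line. Two distinct points on a common line are \emph{collinear}, or \emph{neighbours}. We write $\dist$ for the distance in the collinearity graph. The set of lines through a point $u$ is denoted by $\Lambda_u$, and its cardinality is the \emph{valency} of $u$.

\begin{definition}[\cite{SY}]\label{near}
A \emph{near $2n$-gon} is a partial linear space whose collinearity graph has diameter $n$ and in which, for every point $x$ and line $L$, there is a unique point of $L$ nearest to $x$. Points at distance $n$ are called \emph{opposite}. A \emph{near hexagon} is a near $6$-gon.
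\end{definition}

If the point of $L$ nearest to $x$ is at distance $i$ from $x$, then all other points of $L$ are at distance $i+1$. We use this constantly.

In the incidence graph of a generalized $2n$-gon, two vertices at distance less than $2n$ are joined by a unique shortest path. A generalized $2n$-gon is a near $2n$-gon in which every point has an opposite and lies on at least two lines. In a generalized hexagon, two points at distance $2$ have exactly one common neighbour. A thick generalized $m$-gon with $m$ odd has $s=t$, so semi-finite polygons have even gonality. For these facts see Chapter~1 of \cite{VM}.

We quote two results, neither of which is needed for Theorem~\ref{main}. The first is the classification of Cohen and Tits, combined with the known parameter restrictions for finite hexagons.

\begin{theorem}[\cite{CT}; see also \cite{BDB1}, Section 1]\label{CTthm}
A finite, thick generalized hexagon with three points on each line is isomorphic to exactly one of $H(2)$, the dual of $H(2)$, and $T(2,8)$.
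\end{theorem}

The second follows from the existence of quads \cite{SY} and Cameron's theorem on quadrangles \cite{Ca}.

\begin{theorem}[\cite{BDB1}, Lemma 2.1]\label{five}
In a possibly infinite near polygon with three points on each line, two points at distance $2$ have at most five common neighbours.
\end{theorem}

\subsection{Flows and amenability}
Let $G$ be a topological group. A \emph{$G$-flow} is a non-empty compact Hausdorff space with a continuous action of $G$. The group is \emph{amenable} if every $G$-flow carries an invariant Borel probability measure. An action of $G$ by automorphisms on a geometry with point set $P$ is \emph{continuous} if the stabilizers of points are open. The induced action on $\{0,1\}^P$ is then continuous. The action is \emph{distance-transitive} if, for every $i\geq 0$, it is transitive on the ordered pairs of points at distance $i$.

\section{Near hexagons and their orientations}\label{hex}

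In this section, $\Gamma$ is a near hexagon with three points on each line, and $k\geq 1$ is an integer such that any two points at distance $2$ have at most $k$ common neighbours. For a generalized hexagon we can take $k=1$. In general we can take $k=5$, by Theorem~\ref{five}.

\subsection{The space of orientations at a point}

\begin{definition}
Let $u$ be a point. The pairs $M\setminus\{u\}$, for $M\in\Lambda_u$, form a perfect matching on the neighbours of $u$. An \emph{orientation} of this matching chooses one point of each pair as its \emph{head}; the other point is its \emph{tail}. So the space of orientations at $u$ is
\[ X_u=\prod_{M\in\Lambda_u}(M\setminus\{u\}).\]
Suppose that $x$ is opposite $u$ and $M\in\Lambda_u$. One point of $M\setminus\{u\}$ is at distance $2$ from $x$, and we call it the \emph{head of $M$ for $x$}. The other, the \emph{tail of $M$ for $x$}, is opposite $x$. This defines an orientation $S_u(x)\in X_u$.

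If $x$ and $z$ are both opposite $u$, let $D_u(x,z)$ be the set of lines in $\Lambda_u$ on which $S_u(x)$ and $S_u(z)$ differ. Let $E_u(x,z)=\Lambda_u\setminus D_u(x,z)$ be the set of lines on which they are equal.
\end{definition}

Each edge has only two directions. Hence, for $x,y,z$ opposite $u$,
\begin{equation}\label{cocycle}
D_u(x,z)=D_u(x,y)\sd D_u(y,z),
\end{equation}
where $\sd$ denotes symmetric difference.

\begin{definition}
Two lines are \emph{linked} if some point of one is collinear with some point of the other. For a line $L$ and a point $u$, let $N_u(L)$ be the set of lines in $\Lambda_u$ which are linked to $L$.
\end{definition}

\begin{lemma}\label{links}
Suppose that $u$ and $x$ are opposite, $M\in\Lambda_u$ and $L\in\Lambda_x$.
\begin{enumerate}
\item If $a\in M$ and $b\in L$ are collinear, then $a$ is the head of $M$ for $x$, and $b$ is the head of $L$ for $u$.
\item We have $1\leq |N_x(M)|\leq k$ and $1\leq |N_u(L)|\leq k$.
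\item The valency of $u$ is infinite if and only if that of $x$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\dist(a,x)\leq 2$, and the head is the only point of $M$ with this property. The same argument applies to $b$.

(2) Let $a$ be the head of $M$ for $x$. By (1), the lines in $N_x(M)$ are those joining $x$ to a common neighbour of $a$ and $x$. There is at least one such neighbour and there are at most $k$. The second statement is symmetric.

(3) This follows from (2).
\end{proof}

The next lemma says that moving to a neighbour reverses almost every edge. For finite hexagons, this way of relating the points opposite $u$ to the vertices of a cube is classical (cf.\ \cite{CT}).

\begin{lemma}\label{step}
Suppose that $x$ and $x'$ are distinct points of a line $L$, and that both are opposite $u$. Then $E_u(x,x')=N_u(L)$. In particular, $1\leq |E_u(x,x')|\leq k$.
\end{lemma}

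\begin{proof}
If $M\in\Lambda_u$ is linked to $L$, then some $a\in M$ is collinear with a point of $L$. By Lemma~\ref{links}(1), $a$ is the head of $M$ for both $x$ and $x'$.

Conversely, suppose that $a$ is the head of $M$ for both $x$ and $x'$. Then two points of $L$ are at distance $2$ from $a$. So the point of $L$ nearest to $a$ is at distance $1$, and $M$ is linked to $L$.
\end{proof}

\subsection{Triples of opposite points}

\begin{notation}
A \emph{triad} is a set $\{u,x,z\}$ of three pairwise opposite points. When a triad is fixed, we write
\[ D_u=D_u(x,z),\qquad D_x=D_x(u,z),\qquad D_z=D_z(u,x),\]
and similarly $E_u,E_x,E_z$. The size of a set is taken in $\mathbb{N}\cup\{\infty\}$.

The next three lemmas each single out the point $u$. When we apply one with $x$ or $z$ in this role, we say that it is applied \emph{at} $x$ or \emph{at} $z$.
\end{notation}

\begin{lemma}\label{A}
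Let $\{u,x,z\}$ be a triad with $|E_u|>3k$. Then
\[ |D_x|\leq k|E_z|\qquad\text{and}\qquad |D_z|\leq k|E_x|.\]
\end{lemma}

\begin{proof}
We claim that no line of $D_x$ is linked to a line of $D_z$. Suppose that $L\in D_x$ and $L'\in D_z$ contain collinear points $a\in L$ and $b\in L'$. By Lemma~\ref{links}(1), $a$ is the head of $L$ for $z$. As $L\in D_x$, it is the tail of $L$ for $u$, and so it is opposite $u$. In the same way, $b$ is opposite $u$.

Thus $x,a,b,z$ is a path of length $3$ all of whose points are opposite $u$. By Lemma~\ref{step}, all but at most $3k$ lines of $\Lambda_u$ have their orientation reversed at each of the three steps. These lines belong to $D_u$, so $|E_u|\leq 3k$. This contradiction proves the claim.

By Lemma~\ref{links}(2), each line of $D_x$ is linked to some line through $z$, and by the claim that line is in $E_z$. Each line of $E_z$ is linked to at most $k$ lines through $x$. This gives the first inequality, and the second is symmetric.
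\end{proof}

By Lemma~\ref{links}(3), if one point of a triad has infinite valency, then all three do. We then say that the triad has infinite valency. In this case $D_u$ and $E_u$ cannot both be finite, and likewise at $x$ and $z$.

\begin{lemma}\label{B}
Let $\{u,x,z\}$ be a triad of infinite valency with $|E_u|\leq 3k$. Then either $|E_x|,|E_z|\leq 3k$, or $|D_x|,|D_z|\leq 3k^2$.
\end{lemma}

\begin{proof}
If the first alternative fails, we may assume that $|E_z|>3k$. Lemma~\ref{A} at $z$ gives $|D_x|\leq k|E_u|\leq 3k^2$. Hence $E_x$ is infinite, and Lemma~\ref{A} at $x$ gives $|D_z|\leq k|E_u|\leq 3k^2$.
\end{proof}

We obtain inequalities in the other direction by moving $u$ along a line. This almost interchanges the sets $D$ and $E$ at the other two points.

\begin{lemma}\label{C}
Let $\{u,x,z\}$ be a triad of infinite valency with $E_u\neq\emptyset$. Then at least one of the following holds:
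\begin{enumerate}
\item[(i)] $|D_x|\leq 4k$ and $|D_z|\leq 4k$;
\item[(ii)] $|E_x|\leq k|D_z|+4k^2$ and $|E_z|\leq k|D_x|+4k^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $M\in E_u$. The tail $u'$ of $M$ is the same for $x$ and for $z$, so $\{u',x,z\}$ is a triad of infinite valency. Denote its sets by $D'_x$, $E'_x$, $D'_z$, $E'_z$ and $E'_{u'}$.

By Lemma~\ref{step}, $D_x(u,u')=\Lambda_x\setminus N_x(M)$. So (\ref{cocycle}) gives
\[ D'_x=E_x\sd N_x(M)\qquad\text{and}\qquad E'_x=D_x\sd N_x(M),\]
where $|N_x(M)|\leq k$. The same holds with $z$ in place of $x$.

Suppose first that $|E'_{u'}|>3k$. Applying Lemma~\ref{A} to the new triad,
\[ |E_x|\leq |D'_x|+k\leq k|E'_z|+k\leq k|D_z|+k^2+k.\]
The same holds with $x$ and $z$ interchanged, so we have (ii).

Now suppose that $|E'_{u'}|\leq 3k$, and apply Lemma~\ref{B} to the new triad. If $|E'_x|,|E'_z|\leq 3k$, then $|D_x|,|D_z|\leq 4k$, which is (i). Otherwise $|D'_x|,|D'_z|\leq 3k^2$. Then $|E_x|,|E_z|\leq 3k^2+k$, which implies (ii).
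\end{proof}

We can now prove the bound described in the Introduction.

\begin{proposition}\label{bound}
Let $\{u,x,z\}$ be a triad of infinite valency.
\begin{enumerate}
\item If $D_u$ is finite, then $|D_u|\leq 4k$.
\item If $E_u$ is finite, then $|E_u|\leq 8k^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose that $4k<|D_u|<\infty$. Then $E_u$ is infinite, so Lemma~\ref{A} gives
\begin{equation}\label{two}
|D_x|\leq k|E_z|\qquad\text{and}\qquad |D_z|\leq k|E_x|.
\end{equation}
We check that $E_x\neq\emptyset$. Otherwise $D_z=\emptyset$ by (\ref{two}), so $E_z$ is infinite. Lemma~\ref{A} at $z$ then gives $|D_u|\leq k|E_x|=0$, which is false.

We may therefore apply Lemma~\ref{C} at $x$. Alternative (i) fails because $|D_u|>4k$. Hence $|E_z|\leq k|D_u|+4k^2$, and $E_z$ is finite. Interchanging $x$ and $z$, we see that $E_x$ is finite too. So $D_x$ is infinite while $E_z$ is finite, contrary to (\ref{two}).

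(2) Here $D_u$ is infinite, and we may assume that $|E_u|>3k$. If $|E_x|\leq 3k$, then Lemma~\ref{B} at $x$ gives $|E_u|\leq 3k$ or $|D_u|\leq 3k^2$, and both are false. So $|E_x|>3k$, and Lemma~\ref{A} at $x$ gives $|D_z|\leq k|E_u|<\infty$. By symmetry $D_x$ is finite, and therefore $E_x$ is infinite.

Apply Lemma~\ref{C} at $u$. Alternative (ii) fails, since $E_x$ is infinite and $D_z$ is finite. Hence $|D_z|\leq 4k$. Now apply Lemma~\ref{C} at $x$. Alternative (i) fails, since $D_u$ is infinite. Hence $|E_u|\leq k|D_z|+4k^2\leq 8k^2$.
\end{proof}

\subsection{Infinite valency}

The following is the central result of the paper.

\begin{theorem}\label{valency}
Every point of $\Gamma$ which has an opposite has finite valency.
\end{theorem}

\begin{proof}
Suppose that $u$ has infinite valency and that $x$ is opposite $u$. We construct points $x=z_0,z_1,z_2,\ldots$, all opposite $u$, and lines $L_1,L_2,\ldots$ such that for every $j\geq 1$:
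\begin{enumerate}
\item[(a)] $z_{j-1}$ and $z_j$ are distinct points of $L_j$;
\item[(b)] $N_u(L_j)$ is disjoint from $F_{j-1}=N_u(L_1)\cup\dots\cup N_u(L_{j-1})$;
\item[(c)] if $\dist(x,z_{j-1})=2$, then $\dist(x,z_j)=3$.
\end{enumerate}

Suppose that we have reached $z_{j-1}$. By Lemma~\ref{links}, this point has infinite valency, the set $F_{j-1}$ is finite, and only finitely many lines through $z_{j-1}$ are linked to a member of $F_{j-1}$. Exclude these lines. If $\dist(x,z_{j-1})=2$, exclude also the at most $k$ lines through $z_{j-1}$ which contain a neighbour of $x$. Let $L_j$ be any remaining line through $z_{j-1}$, and let $z_j$ be its tail for $u$. Then $z_j$ is opposite $u$, and (a) and (b) hold. If $\dist(x,z_{j-1})=2$, then $z_{j-1}$ is the point of $L_j$ nearest to $x$, so (c) holds.

The sets $N_u(L_i)$ are finite, non-empty and pairwise disjoint, so $j\leq |F_j|<\infty$. Consider the orientations $S_u(z_0),\ldots,S_u(z_j)$. By Lemma~\ref{step}, a line in $F_j$ is reversed at exactly $j-1$ of the $j$ steps, and every other line of $\Lambda_u$ is reversed at all of them. Therefore
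\[ F_j=\begin{cases} D_u(x,z_j)&\text{if $j$ is even,}\\ E_u(x,z_j)&\text{if $j$ is odd.}\end{cases}\]

Let $j>8k^2$. Then each of $D_u(x,z_j)$ and $E_u(x,z_j)$ has more than $8k^2$ elements, and one of them is finite. In particular $z_j\neq x$. By Lemma~\ref{step}, $z_j$ is not collinear with $x$. By Proposition~\ref{bound}, $\{u,x,z_j\}$ is not a triad, so $z_j$ is not opposite $x$. Thus $\dist(x,z_j)=2$ for every $j>8k^2$, which contradicts (c).
\end{proof}

\subsection{The finiteness theorems}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{class}]
A generalized hexagon is a near hexagon in which every point has an opposite, and we can take $k=1$. By Theorem~\ref{valency}, every point has finitely many neighbours. The collinearity graph has diameter $3$, so it is finite. The corollary now follows from Theorem~\ref{CTthm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nearthm}]
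For each $i$, the relation $\dist(x,y)\leq i$ is first-order definable from incidence. So the near hexagons with three points on each line form an elementary class. If there were no bound $c$, the compactness theorem would give a member of this class containing a point which has an opposite and has infinite valency. This contradicts Theorem~\ref{valency}, which applies with $k=5$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{nearcor}]
It is enough to show that every point has valency at most $c$, as $\Gamma$ then has at most $1+2c+(2c)^2+(2c)^3$ points. In case (1) this is Theorem~\ref{nearthm}. In case (2) it follows because some point has an opposite.

We show that (3) implies (1). Let $H$ be the subhexagon, and suppose that a point $x$ of $\Gamma$ has no opposite. Then $x\notin H$, and every line of $H$ contains exactly one neighbour of $x$. Let $O$ be the set of neighbours of $x$ in $H$. No two points of $O$ are opposite.

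Fix $y\in O$, and let $z\in H$ be at distance $2$ from $y$. The points $y$ and $z$ have only one common neighbour in $H$, so some line of $H$ through $z$ contains no neighbour of $y$. The other two points of this line are opposite $y$, so they are not in $O$. Hence $z\in O$. But a line of $H$ whose nearest point to $y$ is a neighbour of $y$ contains two such points $z$. This is a contradiction.
\end{proof}

\begin{example}
The hypothesis in Theorem~\ref{nearthm} that the point has an opposite cannot be omitted. Take a line $\{a,b,e\}$ and attach infinitely many new lines at each of $a$ and $b$, using two new points for each line. The incidence graph is a tree and the result is a near hexagon. The points $a$ and $b$ have infinite valency, and neither has an opposite.
\end{example}

\section{Non-amenability}\label{nonamen}

In this section, $\Gamma$ is a semi-finite generalized $2n$-gon with point set $P$ and $s+1$ points on each line, where $n,s\geq 2$. We now choose a head on every line of $\Gamma$ at once, requiring that a point is the head of all the lines through it or of none. Such an orientation is determined by its set of heads.

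\begin{definition}
Let $X_\Gamma\subseteq\{0,1\}^P$ be the set of all $O\subseteq P$ which meet every line in exactly one point. (These sets are usually called \emph{ovoids}.) We give $X_\Gamma$ the topology induced by the product topology.
\end{definition}

\begin{lemma}\label{flow}
If $G$ acts continuously on $\Gamma$, then $X_\Gamma$ is a $G$-flow.
\end{lemma}

\begin{proof}
The set $X_\Gamma$ is invariant, and it is closed because lines are finite. To see that it is non-empty, it suffices by compactness to find, for each finite set $\mathcal{L}$ of lines, a set of points meeting every member of $\mathcal{L}$ exactly once.

Let $\partial$ be the distance in the incidence graph. For a point $w$ and a line $L$, the number $\partial(w,L)$ is odd and at most $2n-1$. Choose $w$ to maximize $\sum_{L\in\mathcal{L}}\partial(w,L)$. For each $L$, all but one of the lines $M$ through $w$ satisfy $\partial(M,L)=\partial(w,L)+1$. As $w$ has infinite valency, some $M\in\Lambda_w$ satisfies this for all $L\in\mathcal{L}$.

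Take $w'\in M\setminus\{w\}$ and $L\in\mathcal{L}$. If $\partial(w,L)=2n-1$, then $\partial(M,L)=2n$ and $\partial(w',L)=2n-1$. If $\partial(w,L)<2n-1$, then the shortest path from $M$ to $L$ is unique and passes through $w$, so $\partial(w',L)=\partial(w,L)+2$. By the choice of $w$, the second case does not occur. So every $L\in\mathcal{L}$ contains exactly one point which is not opposite $w$, and the set of points not opposite $w$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{amen}]
Suppose that $G$ is amenable, and let $\mu$ be an invariant probability measure on $X_\Gamma$. For $x\in P$, let $\chi_x$ be the characteristic function of the clopen set $\{O\in X_\Gamma: x\in O\}$. For each line $L$ we have $\sum_{x\in L}\chi_x=1$. As $G$ is transitive on points, each $\chi_x$ has integral $p=1/(s+1)$. Thus the functions
\[ f_x=\frac{\chi_x-p}{\sqrt{p(1-p)}}\]
are unit vectors in $L^2(\mu)$, and $\sum_{x\in L}f_x=0$ for each line $L$.

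By distance-transitivity, $\langle f_x,f_y\rangle=\kappa_{\dist(x,y)}$ for some numbers $\kappa_0=1,\kappa_1,\ldots,\kappa_n$. For each $i<n$, there are a point $x$ and a line $L$ whose nearest point to $x$ is at distance $i$. Taking the inner product of $f_x$ with $\sum_{y\in L}f_y$ gives $\kappa_i+s\kappa_{i+1}=0$. Hence $\kappa_i=(-1/s)^i$. (This sequence is familiar from the theory of finite regular near polygons \cite{BCN}.)

Let $u$ and $x$ be opposite points and let $M_1,\ldots,M_r$ be distinct lines through $u$. Let $a_i$ be the point of $M_i$ at distance $n-1$ from $x$, and put $g_i=f_{a_i}+s^{-1}f_u$. For $i\neq j$ we have $\dist(a_i,a_j)=2$, so
\begin{align*}
\langle g_i,g_j\rangle&=\kappa_2+2s^{-1}\kappa_1+s^{-2}=0,\\
\langle g_i,g_i\rangle&=1+2s^{-1}\kappa_1+s^{-2}=1-s^{-2},\\
\langle f_x,g_i\rangle&=\kappa_{n-1}+s^{-1}\kappa_n=(-1/s)^{n-1}(1-s^{-2}).
\end{align*}
Bessel's inequality for the unit vector $f_x$ now gives
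\[ r\,s^{2-2n}(1-s^{-2})\leq 1.\]
Since $s\geq 2$, this bounds $r$, contrary to $u$ having infinite valency.
\end{proof}

\section{Concluding remarks}

The proof of Theorem~\ref{main} uses the diameter in an essential way in Lemma~\ref{A}. Both interior points of a path of length $3$ from $x$ to $z$ are neighbours of an endpoint, so the orientations at $x$ and $z$ decide whether they are opposite $u$. In an octagon there is also a midpoint, which these orientations do not control. We have not been able to answer the following.

\begin{question}
Is every generalized octagon with three points on each line finite?
\end{question}

The size of the lines is used in (\ref{cocycle}) and in Lemma~\ref{step}. If lines have four points, then an orientation at $u$ has three possible values on each line, and two changes need not cancel.

\begin{question}
Is every generalized hexagon with four points on each line finite?
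\end{question}

Finally, our proof of Theorem~\ref{nearthm} does not give a value for $c$. The dual polar space $DH(5,4)$ is a near hexagon with three points on each line and $21$ lines through each point, so $c\geq 21$.

\begin{question}
Does Theorem~\ref{nearthm} hold with $c=21$?
\end{question}

\end{document}
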